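# Herman's conjecture on invariant tori: a proof at elliptic points and a counterexample at KAM tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every neighbourhood of a Diophantine elliptic fixed point of a real-analytic symplectic map contains a set of positive measure filled with invariant Lagrangian tori. No nondegeneracy is assumed. The same holds for Diophantine elliptic equilibria of Hamiltonian flows, and for Diophantine elliptic tori of any dimension with nondegenerate tangential twist. In contrast, the version of Herman's conjecture for Lagrangian tori is false. In five or more degrees of freedom, every Diophantine vector is the frequency of an analytic KAM torus near which the KAM tori have measure zero.

## 1. Introduction

KAM theorems need a nondegeneracy condition on the frequencies. The weakest one in general use is Rüssmann's: the frequencies do not lie in a hyperplane. Herman's method derives theorems under this condition from a Whitney-smooth theorem with counterterms; see [BHS], and [S] for the reversible context 2. Herman also conjectured that, near a Diophantine motion of an analytic system, no such condition is needed.

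A vector $\omega\in\mathbb R^d$ is *Diophantine* if, for some $\gamma,\tau>0$, $|k\cdot\omega|\ge\gamma|k|^{-\tau}$ for all $k\in\mathbb Z^d\setminus\{0\}$. Here $|k|$ is the $\ell^1$ norm. A *KAM torus* is an invariant real-analytic Lagrangian torus on which the dynamics is analytically conjugate to a Diophantine translation. The conjecture says that, in a real-analytic system, KAM tori fill a set of positive Lebesgue measure in every neighbourhood of:

* **(H1)** a Diophantine elliptic fixed point of a symplectic map;
* **(H2)** a Diophantine elliptic equilibrium of a Hamiltonian flow;
* **(H3)** a KAM torus of a Hamiltonian flow.

Herman's ICM lecture [H] poses the problem for fixed points. Forms (H2) and (H3) are stated together by Fayad and Krikorian [FK].

### Previous results

Rüssmann [R] settled area-preserving maps and flows with two degrees of freedom. Eliasson, Fayad and Krikorian [EFK1, EFK2] proved (H2) and (H3) when the Birkhoff normal form satisfies Rüssmann's condition. In the degenerate case they found a subvariety foliated by tori, in general of measure zero. At an equilibrium those tori are only known to be complex. Bounemoura and Farré [BF] proved a finite-time version of (H3). Counterexamples were known for smooth or Gevrey Hamiltonians [EFK2, FS], and for analytic tori with Liouville frequency [FF].

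Proofs at elliptic points, under a Bruno condition, were announced in preprints of Garay [G] and of Garay and van Straten [GS]. To my knowledge these remain unpublished. The survey [FK], written after [G], lists (H2) and (H3) as open, and [FF, BF] list (H3) as open. The preprint [G] describes the case of KAM tori as similar to that of equilibria. Theorem B below shows that (H3) is false, so a proof of (H1) or (H2) has to distinguish the two cases. Nothing from [G, GS] is used here.

### Results

Let $d=r+n$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. On $\mathbb T^r\times\mathbb R^r\times\mathbb R^{2n}$ we use canonical coordinates $(\theta,y,z)$, with $z=(q,p)$, and put
$$I_j=\tfrac12(q_j^2+p_j^2),\qquad \rho=(y,I).$$
Give $y$ weight 2 and $z$ weight 1. The symbol $O_j$ denotes a function whose Taylor series in $(y,z)$ contains only terms of weight at least $j$.

A *Diophantine $r$-torus* of a real-analytic Hamiltonian $H$ is a torus given by $\{y=0,z=0\}$ in real-analytic canonical coordinates in which
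$$H=\mathrm{const}+\omega\cdot\rho+O_3,\qquad \omega\in\mathbb R^d\text{ Diophantine}.$$
Birkhoff normalization, by successive time-one maps of Hamiltonians of weights $3,4,\dots$, formally reduces $H$ to $\mathrm{const}+N(y,I)$, where $N(y,J)=\omega\cdot(y,J)+\cdots$ is a formal power series. The *twist matrix* is the $r\times r$ matrix $A=\partial_y^2N(0)$. The torus is *twisted* if $A$ is invertible. For $r=0$ this condition is empty.

**Theorem A.** *Every neighbourhood of a twisted Diophantine $r$-torus, $0\le r\le d$, of a real-analytic Hamiltonian contains a set of positive Lebesgue measure filled with KAM tori.*

**Corollary.** *(H1) and (H2) hold in every dimension.*

**Theorem B.** *Let $d\ge5$ and let $\omega\in\mathbb R^d$ be Diophantine. There is a real-analytic Hamiltonian $H(\vartheta,\rho)=\omega\cdot\rho+O(|\rho|^2)$ on a neighbourhood $U$ of $\mathbb T^d\times\{0\}$ such that the union of all invariant Lagrangian $C^1$ tori in $U$ that carry a dense orbit has measure zero. In particular, (H3) is false. Moreover $H$ is even in $\vartheta$, so its flow is reversible.*

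Theorem B does not exclude resonant invariant tori. The cases $d=3,4$ of (H3) are not settled here.

### Method

If the normal form at an elliptic point is nonlinear, it has nondegenerate twist on some face of the orthant of actions. On that face we can move the tangential frequency along a line with integer direction. The small divisors then vanish only near real values of the parameter. A boundary uniqueness theorem transfers the Diophantine property to the full frequency vectors of new, higher-dimensional tori. We repeat this until the dimension can no longer be raised. At that stage a convergence argument produces the Lagrangian tori.

Without twist, the frequency may be forced to move on a parabola. The zeros of the small divisors are then dense in the complex plane and uniqueness fails. This gives Theorem B.

Several ingredients have known sources. Counterterms go back to Moser [M] and Herman. Complex frequencies were used by Arnold [A], and boundary uniqueness for them by Carminati, Marmi and Sauzin [CMS]. The passage from one Diophantine point to almost all is in the spirit of Pyartli [Py] and Kleinbock [K]. Section 6 adapts an idea of [R, EFK2]. The series in Section 8 are of the type introduced by Wolff [W].

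## 2. A counterterm theorem with complex frequencies

We drop additive constants from Hamiltonians. Multiplying $H$ by a positive constant affects none of the notions above. Nor does the rescaling
$$H_\varepsilon(\theta,y,z)=\varepsilon^{-2}H(\theta,\varepsilon^2y,\varepsilon z).$$

For $\tau>0$ let $\mathcal M_\tau$ be the closed set of all $\xi=(\alpha,\beta)\in\mathbb C^r\times\mathbb C^n$ such that
$$|k\cdot\alpha+\ell\cdot\beta|\ge(2+|k|)^{-\tau}\quad\text{for all }(k,\ell)\in\mathbb Z^r\times\mathbb Z^n\setminus\{0\},\ |\ell|\le2. \tag{1}$$
These sets increase with $\tau$, and every Diophantine vector lies in one of them.

Let $D_s$ be the complex domain $\{|\operatorname{Im}\theta|,|y|,|z|<s\}$, and let $\|\cdot\|_s$ be the supremum norm of holomorphic functions on it.

The first Birkhoff step gives
$$A=\text{mean over }\theta\text{ of }\partial_y^2H(\theta,0,0)\;+\;\mathcal Q. \tag{2}$$
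Here $\mathcal Q$ is quadratic in the coefficients of the monomials $y_iz_j$ of $H$, and involves only the divisors $k\cdot\alpha\pm\beta_j$, where $\omega=(\alpha,\beta)$. Indeed, functions of weight 3 are odd in $z$, so only their terms linear in $z$ contribute to their Poisson bracket at $z=0$. For $\omega\in\mathcal M_\tau$, the quadratic map $\mathcal Q$ is bounded in the norm $\|\cdot\|_s$ by a constant depending only on $d,\tau,s$.

**Proposition 1.** *Fix $\tau,s>0$. There are $\delta>0$ and $C^\infty$ maps $\lambda(\xi,P)\in\mathbb C^d$ and $\Phi(\xi,P)$, defined for all $\xi\in\mathbb C^d$ and $\|P\|_s<\delta$, with the following properties. Each $\Phi(\xi,P):D_{s/2}\to D_s$ is a holomorphic embedding close to the identity, and smoothness refers to the norm $\|\Phi-\mathrm{id}\|_{s/2}$.*

*(a) Both maps are holomorphic in $P$ and commute with complex conjugation. Their differentials are complex linear at every point with $\xi\in\mathcal M_\tau$.*

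*(b) If $\xi\in\mathcal M_\tau$, then $\Phi$ is symplectic and*
$$\big((\xi+\lambda)\cdot\rho+P\big)\circ\Phi=\mathrm{const}+\xi\cdot\rho+O_3 .$$

*(c) If $P=O_3$, then $\lambda=0$ and $\Phi=\mathrm{id}$ for all $\xi$.*

*Proof.* The letters $C,c,a$ denote positive constants depending only on $d,\tau,s$. Put
$$s_j=\tfrac s4(3+2^{-j}),\qquad \sigma_j=s_j-s_{j+1},\qquad \delta_j=\delta_0^{(3/2)^j},$$
$$K_j=C\sigma_j^{-1}\log(1/\delta_j),\qquad h_j=\tfrac12(2+K_j)^{-\tau-1}.$$
Let $\mathcal U_j$ be the open $h_j$-neighbourhood of $\mathcal M_\tau$ in the maximum norm. On $\mathcal U_j$, the inequalities (1) with $|k|\le K_j$ hold with an extra factor $1/2$.

Write $[f]$ for the part of $f$ of weight at most 2. We construct $\lambda_j$ and symplectic maps $\Phi_j:D_{s_j}\to D_s$, holomorphic in $\xi\in\mathcal U_j$ and $\|P\|_s<c\delta_0$, such that
$$((\xi+\lambda_j)\cdot\rho+P)\circ\Phi_j=\mathrm{const}+\xi\cdot\rho+E_j+R_j,$$
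$$E_j=[E_j],\quad R_j=O_3,\quad \|E_j\|_{s_j}\le\delta_j,\quad \|R_j\|_{s_j}+\|\Phi_j-\mathrm{id}\|_{s_j}\le\delta_0^{1/2}.$$
We start with $\lambda_0=0$ and $\Phi_0=\mathrm{id}$.

On polynomials of weight at most 2, the operator $\{\xi\cdot\rho,\cdot\}$ is diagonal in the Fourier–Taylor basis formed with $y$ and $q\pm ip$. Its eigenvalues are $i(k\cdot\alpha+\ell\cdot\beta)$ with $|\ell|\le2$. The index $(k,\ell)=0$ occurs exactly for $1,\rho_1,\dots,\rho_d$. Let $\Pi$ be the projection onto their span, and let $\mathsf T$ be the truncation to $|k|\le K_j$. Dividing by the eigenvalues defines an operator $S$, zero on the remaining modes, with
$$\{\xi\cdot\rho,SG\}=-(\mathsf T-\Pi)G,\qquad \|SG\|_{u-\sigma}\le C\sigma^{-a}\|G\|_u$$
for $s/2\le u-\sigma<u\le s$.

The operator $\mathcal AG=[\{R_j,SG\}]$ strictly raises weight, so $\mathcal A^3=0$. For $\mu\in\mathbb C^d$ put
$$f=E_j+(\mu\cdot\rho)\circ\Phi_j,\qquad G=(1+\mathcal A+\mathcal A^2)[f],\qquad \chi=SG .$$
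Since $G=[f]+\mathcal AG$, we have
$$\big[f+\{\xi\cdot\rho+R_j,\chi\}\big]=\Pi G+(1-\mathsf T)G. \tag{3}$$

The expression $\Pi G$ is affine in $\mu$, and $S(\mu\cdot\rho)=0$. Estimating on $D_{s/2}$, with a loss of domain bounded below independently of $j$, gives
$$\Pi G=\mu\cdot\rho+O(\delta_j+\delta_0^{1/2}|\mu|).$$
So there is a unique $\mu$ for which $\Pi G$ is constant. It is holomorphic in $(\xi,P)$, and $|\mu|\le C\delta_j$.

Let $\lambda_{j+1}=\lambda_j+\mu$, and let $\Phi_{j+1}$ be $\Phi_j$ composed with the time-one map of $\chi$. On $D_{s_j-\sigma_j/2}$ the functions $G$, $\chi$ and $\{\xi\cdot\rho,\chi\}$ are $O(\sigma_j^{-a}\delta_j)$. By Taylor's formula and Cauchy's estimates, the new Hamiltonian on $D_{s_{j+1}}$ is
$$\mathrm{const}+\xi\cdot\rho+R_j+f+\{\xi\cdot\rho+R_j,\chi\}+O(\sigma_j^{-a}\delta_j^2).$$
By (3),
$$\|E_{j+1}\|_{s_{j+1}}\le C\sigma_j^{-a}\delta_j\big(\delta_j+e^{-c\sigma_jK_j}\big)\le\delta_{j+1}.$$
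The increments of $\lambda_j,\Phi_j,R_j$ are $O(\sigma_j^{-a}\delta_j)$. For small $\delta_0$ this closes the induction. If $P=O_3$, all increments vanish.

Choose conjugation-invariant smooth cutoffs $0\le\psi_j(\xi)\le1$, equal to 1 near $\mathcal M_\tau$ and supported in its $h_j/2$-neighbourhood, with $|D^l\psi_j|\le C_lh_j^{-l}$. Set
$$\lambda=\sum_j\psi_j(\lambda_{j+1}-\lambda_j),\qquad \Phi=\mathrm{id}+\sum_j\psi_j(\Phi_{j+1}-\Phi_j).$$
For every $l$ we have $\sum_j\sigma_j^{-a}h_j^{-l}\delta_j<\infty$. By Cauchy's estimates, both series converge with all derivatives for $\|P\|_s<\delta=c\delta_0/2$. Each term is holomorphic in $P$, and is holomorphic in $\xi$ near $\mathcal M_\tau$. Properties (a)–(c) follow. ∎

## 3. Propagation of the Diophantine property

Call $u\in\mathbb R^n$ *nonintegral* if $\ell\cdot u\notin\mathbb Z$ for all $\ell\in\mathbb Z^n$ with $0<|\ell|\le2$. This is an open condition.

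We use two classical facts.

* **Luzin–Privalov** (see [Po, Ch. 6]). Suppose a function is holomorphic in a Jordan domain with rectifiable boundary and tends to zero at each point of a boundary set of positive length. Then it vanishes identically.
* **Sublevel estimate** [Py]. If $f$ is real and $|f^{(j)}|\ge c$ on an interval, with $j\ge1$, then $\{|f|<t\}$ has measure at most $C_j(t/c)^{1/j}$ in that interval.

**Lemma 2.** *Let $\tau'=2\tau+d+3$ and $\Delta=\{\zeta\in\mathbb C:\operatorname{Re}\zeta\ge0,\ |\zeta|\le\delta\}$. Let $\xi=(\alpha,\beta):\Delta\to\mathbb C^r\times\mathbb C^n$ be $C^1$, and $C^\infty$ away from $0$, with $\xi(\bar\zeta)=\overline{\xi(\zeta)}$. Assume that:*

1. *$\xi(0)$ is Diophantine and lies in $\mathcal M_\tau$;*
2. *$\alpha(\zeta)=\alpha(0)+\zeta v$ with $v\in\mathbb Z^r$;*
3. *the differential of $\beta$ at $0$ is $\zeta\mapsto\zeta u$ with $u$ nonintegral;*
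4. *$\bar\partial\xi(\zeta)=0$ at each interior point where $\xi(\zeta)\in\mathcal M_{\tau'}$.*

*Then the set of real $x$ for which $\xi(x)$ is Diophantine and lies in $\mathcal M_{\tau'}$ has positive measure in every interval $(0,\delta')$.*

*Proof.* We may shrink $\delta$. The constants below do not depend on this.

*Step 1: a domain of holomorphy.* Consider a divisor $D(\zeta)=k\cdot\alpha(\zeta)+\ell\cdot\beta(\zeta)$ from (1). If $\ell=0$ and $k\cdot v=0$, it is constant and satisfies (1). In all other cases $|k\cdot v+\ell\cdot u|$ is bounded below, uniformly in $(k,\ell)$. The function $\beta(\zeta)-\zeta u$ has a small Lipschitz constant on $\Delta$. Hence
$$|D(\zeta)-D(\zeta')|\ge c|\zeta-\zeta'|.$$

The bad set $B=\{|D|<(2+|k|)^{-\tau'}\}$ therefore has diameter $O((2+|k|)^{-\tau'})$. It is symmetric about the real axis. If it is nonempty, choose $\zeta_B\in B$ and put $x_B=\operatorname{Re}\zeta_B$. Then
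$$B\subset\{x+iy:|x-x_B|+|y|<r_B\},\qquad r_B=C(2+|k|)^{-\tau'}.$$

Since $\xi(0)\in\mathcal M_\tau$,
$$\tfrac12(2+|k|)^{-\tau}\le|D(\zeta_B)-D(0)|\le C(2+|k|)|\zeta_B|.$$
Thus $r_B\le C|\zeta_B|^2(2+|k|)^{-d-1}$. For small $\delta$ this implies $|\zeta_B|\le2x_B$ and $r_B\le x_B/2$. Consequently the intervals $(x_B-r_B,x_B+r_B)$ that meet $[0,x]$ have total length $O(x^2)$.

The function $h(x)=\sup_B(r_B-|x-x_B|)_+$, taken to be zero if there are no bad sets, is 1-Lipschitz and $O(x^2)$. The set $E=\{x\in(0,\delta/2):h(x)=0\}$ has density one at $0$ from the right. The set
$$W=\{x+iy:0<x<\delta/2,\ h(x)<y<\delta/2\}$$
is a Jordan domain with rectifiable boundary, and $E\cup\{0\}\subset\partial W$. We have $\xi(W\cup E)\subset\mathcal M_{\tau'}$, so $\xi$ is holomorphic in $W$.

*Step 2: nondegeneracy in a subspace containing $\xi(0)$.* Let $V$ be the complex span of $\xi(W)$, and let $m=\dim V$. By continuity, $V$ contains $\xi(0)$ and all derivatives $\partial_x^j\xi(x)$ with $x\in E$ and $j\ge0$.

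The Wronskian $\xi\wedge\xi'\wedge\dots\wedge\xi^{(m-1)}$ takes values in $\Lambda^mV\simeq\mathbb C$. It is holomorphic in $W$ and not identically zero. It extends continuously to the points of $E$. By the Luzin–Privalov theorem it is nonzero at almost every $x_0\in E$.

Fix such an $x_0$. The real vectors $\partial_x^j\xi(x_0)$, $0\le j<m$, form a basis of $V_{\mathbb R}=V\cap\mathbb R^d$. Let $\pi$ be the orthogonal projection of $\mathbb R^d$ onto $V_{\mathbb R}$. There are an interval $X$ about $x_0$ and $c>0$ with the following property: for every unit vector $e\in V_{\mathbb R}$, some derivative of $e\cdot\xi$ of order less than $m$ has modulus at least $c$ throughout $X$. The sublevel estimate gives, uniformly in $e$,
$$\operatorname{meas}\{x\in X:|e\cdot\xi(x)|<t\}\le Ct^{1/d}.$$

*Step 3: Borel–Cantelli.* Let $\tau_0$ be a Diophantine exponent of $\xi(0)$, and let $K\in\mathbb Z^d\setminus\{0\}$. Since $\xi(0)\in V_{\mathbb R}$,
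$$|\pi K|\ge c|K\cdot\xi(0)|\ge c'|K|^{-\tau_0}.$$
For $x\in E$ we have $K\cdot\xi(x)=\pi K\cdot\xi(x)$. Hence the zero set of $K\cdot\xi$ in $E\cap X$ is null, and
$$\operatorname{meas}\{x\in E\cap X:|K\cdot\xi(x)|<|K|^{-\tau_0-d(d+1)}\}\le C|K|^{-d-1}.$$
This is summable over $K$. So $\xi(x)$ is Diophantine for almost every $x\in E\cap X$, and therefore for almost every $x\in E$. ∎

The next lemma supplies directions satisfying hypotheses 2 and 3.

**Lemma 3.** *Let $(\alpha,\beta)\in\mathbb R^r\times\mathbb R^n$ have rationally independent components, and let $a:\mathbb R^r\to\mathbb R^n$ be linear. The pairs $(v,b)\in\mathbb Z^r\times\mathbb R$ for which $av+b(\beta-a\alpha)$ is nonintegral span $\mathbb R^{r+1}$.*

*Proof.* Suppose $0<|\ell|\le2$ and $\ell\cdot(\beta-a\alpha)=0$. Rational independence gives $a^{\mathsf T}\ell\notin\mathbb Q^r$. So $\{v\in\mathbb Z^r:\ell\cdot av\in\mathbb Z\}$ is a subgroup of rank less than $r$. The integer vectors outside these finitely many subgroups span $\mathbb R^r$. For each of them, the remaining $\ell$ exclude only countably many $b$. ∎

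## 4. Raising the dimension

**Lemma 4.** *Let $L_m$ be a nonzero real homogeneous polynomial of degree $m\ge2$ on $\mathbb R^n$. There is a nonempty $F\subset\{1,\dots,n\}$ such that the restriction of $L_m$ to the coordinate subspace $\mathbb R^F$ has invertible Hessian at some point of $(0,\infty)^F$.*

*Proof.* Take $F$ minimal such that the restriction is nonzero. Every monomial of the restriction then contains every variable $J_i$, $i\in F$. Let $cJ^\nu$ be its lexicographically largest monomial. In the polynomial $\det(J_iJ_j\partial_i\partial_jL_m)_{i,j\in F}$ on $\mathbb R^F$, the coefficient of $J^{|F|\nu}$ is
$$c^{|F|}\det(\nu_i\nu_j-\delta_{ij}\nu_i)=(-c)^{|F|}(1-m)\prod_{i\in F}\nu_i\ne0.$$
A nonzero polynomial cannot vanish on all of $(0,\infty)^F$. ∎

Let $T$ be a twisted Diophantine $r$-torus with frequency $\omega=(\alpha_*,\beta_*)$ and normal form $N$. Let $y=Y(J)$ be the formal solution of $\partial_yN(y,J)=\alpha_*$ with $Y(0)=0$. Define the *reduced normal form*
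$$L(J)=N(Y(J),J)-\alpha_*\cdot Y(J)-\beta_*\cdot J .$$
It has no terms of degree below 2, and
$$\nabla N(Y(J),J)=\omega+(0,\nabla L(J)). \tag{4}$$

**Proposition 5.** *If $L\ne0$, every tubular neighbourhood of $T$ contains a twisted Diophantine torus of dimension greater than $r$ whose fundamental group maps onto that of the neighbourhood.*

*Proof.* Let $L_m$ be the lowest nonzero homogeneous part of $L$. Take $F$ from Lemma 4 and put $r'=r+|F|$. A superscript $\parallel$ denotes the components of a vector in $\mathbb C^d$ corresponding to $y$ and to $I_i$, $i\in F$. A superscript $\perp$ denotes the others.

For $X=(\eta,x)\in\mathbb C^r\times\mathbb C^F$, where $\mathbb C^F\subset\mathbb C^n$, put
$$g(X)=(A\eta,\ B\eta+\nabla L_m(x))\in\mathbb C^d,\qquad B=\partial_J\partial_yN(0).$$
Call $X$ *regular* if it is real, $x\in(0,\infty)^F$, and $Dg^\parallel(X)$ is invertible. The matrix $Dg^\parallel$ is block triangular, so regular points exist by Lemma 4 and the twist condition.

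*Step 1: an integer direction.* We claim that there are a regular $X_0$ and $b\in\mathbb R$ such that
$$g(X_0)+b\omega=(v,u_0),\qquad v\in\mathbb Z^{r'},\quad u_0\text{ nonintegral}, \tag{5}$$
in the splitting $(\parallel,\perp)$.

For $j>0$, the dilation $(\eta,x)\mapsto(j\eta,j^{1/(m-1)}x)$ preserves regularity and multiplies $g$ by $j$. Dilating a regular point at which $g^\parallel$ is rational, we get one at which $g^\parallel=v_0\in\mathbb Z^{r'}$. Near that point write $g^\perp=G(g^\parallel)$, and let $a=DG(v_0)$. By Lemma 3, choose $(v_1,b)$ with $av_1+b(\omega^\perp-a\omega^\parallel)$ nonintegral.

For a large integer $j$, dilate by $j$ the nearby point at which $g^\parallel=v_0+(v_1-b\omega^\parallel)/j$. This gives the equality in (5) with
$$v=jv_0+v_1,\qquad u_0=jG(v_0)+av_1+b(\omega^\perp-a\omega^\parallel)+O(1/j).$$
There are arbitrarily large $j$ for which $jG(v_0)$ is arbitrarily close to an integer vector. This proves the claim.

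*Step 2: a curve of frequencies.* Let $N^m$ and $Y^m$ be the truncations of $N$ and $Y$ at degree $m$. After finitely many Birkhoff steps, $H=N^m(\rho)+O_{2m+1}$. For small complex $\varepsilon$ and $X$ near $X_0$, put
$$t=\varepsilon^2,\qquad \kappa=1+bt^{m-1},\qquad c=\big(t^{-1}Y^m(tx)+t^{m-2}\eta,\ x\big)\in\mathbb C^d.$$
The vector $c$ is holomorphic in $(X,t)$. By (4),
$$\nabla N^m(tc)=\omega+t^{m-1}g(X)+O(t^m). \tag{6}$$

In $H_\varepsilon$, pass to symplectic polar coordinates in the planes $i\in F$, and use $\rho'=\rho-c$ as actions. There are now $r'$ angles. On a fixed domain $D_s$ in these variables,
$$\kappa H_\varepsilon=\mathrm{const}+\kappa\nabla N^m(tc)\cdot\rho'+P,\qquad P=P_0+\varepsilon^{2m-1}P_1.$$
Here $P_0=O(t)$ is the part of $\kappa t^{-1}N^m(tc+t\rho')$ of degree at least 2 in $\rho'$. Both $P_0$ and $P_1$ are bounded and holomorphic in all variables, including $(X,\varepsilon)$.

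For the new splitting, choose $\tau$ with $\omega\in\mathcal M_\tau$, and apply Proposition 1 with $\tau'=2\tau+d+3$. Since $P_0=O_4$, properties (a) and (c) give
$$\lambda(\xi,P)=\varepsilon^{2m-1}\tilde\lambda(\xi,X,\varepsilon),\qquad \Phi(\xi,P)=\mathrm{id}+O(\varepsilon^{2m-1}), \tag{7}$$
where $\tilde\lambda=\int_0^1D_P\lambda(\xi,P_0+\sigma\varepsilon^{2m-1}P_1)P_1\,d\sigma$ is smooth.

We solve
$$\xi+\lambda(\xi,P)=\kappa\nabla N^m(tc),\qquad \xi=\omega+t^{m-1}(v,u), \tag{8}$$
for $(X,u)$. By (6) and (7), after subtracting $\omega$ and dividing by $t^{m-1}$ this reads
$$(v,u)=g(X)+b\omega+\varepsilon\cdot(\text{a smooth function of }X,u,\varepsilon).$$
At $\varepsilon=0$ it has the nondegenerate solution $(X_0,u_0)$. The real implicit function theorem gives a $C^\infty$ solution $(X(\varepsilon),u(\varepsilon))$ on a complex disc. By uniqueness, the solution commutes with conjugation.

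If $\varepsilon\ne0$ and $\xi\in\mathcal M_{\tau'}$, the linearization of (8) is complex linear. So the differential of the solution is complex linear there too.

Put $\zeta=\varepsilon^{2m-2}$, using the principal root on $\operatorname{Re}\zeta\ge0$. The map
$$\xi(\zeta)=\omega+\zeta\big(v,\,u(\zeta^{1/(2m-2)})\big)$$
has differential $(v,u_0)\,d\zeta+O(|\varepsilon|)$, so it is $C^1$ up to $0$. It satisfies all hypotheses of Lemma 2. Hence there are arbitrarily small real $\varepsilon>0$ for which $\xi$ is Diophantine and lies in $\mathcal M_{\tau'}$.

For these $\varepsilon$, Proposition 1(b) gives a real Diophantine $r'$-torus. It lies within $O(\varepsilon)$ of $T$ in the original variables. It is homotopic to the product of $T$ with $|F|$ small circles, which gives the statement on fundamental groups.

*Step 3: the new torus is twisted.* By (7), the transformed Hamiltonian is $\xi\cdot\rho'+P_0+O(\varepsilon^{2m-1})$. By (2), its twist matrix is
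$$\kappa t\mathcal H+O(\varepsilon^{2m-1}),$$
where $\mathcal H$ is the $(\parallel,\parallel)$ block of the Hessian of $N^m$ at $tc$. Differentiating (6) in $X$ gives
$$t\mathcal H\,D_Xc^\parallel=t^{m-1}\big(Dg^\parallel+O(t)\big).$$
Since $D_Xc$ is bounded, $t\mathcal H$ is invertible with inverse $O(t^{1-m})=O(\varepsilon^{2-2m})$. The twist matrix is therefore invertible for small $\varepsilon$. ∎

## 5. Twisted tori come in families

When $r=0$, we regard $\mathbb R^0$ as a point of measure one.

**Proposition 6.** *Let $T$ be a twisted Diophantine $r$-torus and $U$ a neighbourhood of it. After rescaling $H$ and multiplying it by a positive constant, there are an open set $\mathcal O\subset\mathbb R^r$, a compact set $E\subset\mathcal O$ of positive measure, and $C^\infty$ families, indexed by $\alpha\in\mathcal O$, of vectors $\xi_\alpha\in\mathbb R^d$ and of real holomorphic maps $\Psi_\alpha$ on a fixed domain $D_s$, such that:*

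*(i) For $\alpha\in E$, the map $\Psi_\alpha$ is symplectic and $H\circ\Psi_\alpha=\mathrm{const}+\xi_\alpha\cdot\rho+O_3$. The vectors $\xi_\alpha$, $\alpha\in E$, are Diophantine with common constants. The corresponding tori $T_\alpha$ are twisted, lie in $U$, and are homotopic to $T$ in $U$.*

*(ii) The map $(\theta,\alpha,z)\mapsto\Psi_\alpha(\theta,0,z)$ has invertible differential at $z=0$.*

*Proof.* The case $r=0$ is trivial. Otherwise, after two Birkhoff steps and a rescaling,
$$H=\omega\cdot\rho+\varepsilon^2Q(\rho)+\varepsilon^3R,\qquad R=O_5,$$
where $Q$ is the quadratic part of $N$. Translate $y$ by a small $c\in\mathbb C^r$ and multiply by $\kappa$ near 1. The result is $\nu\cdot\rho+P$, with
$$\nu=\kappa\big(\omega+\varepsilon^2\nabla Q(c,0)\big),\qquad P=\kappa\varepsilon^2Q(\rho)+\kappa\varepsilon^3R(\theta,y+c,z).$$

Choose $\tau_0$ with $\omega\in\mathcal M_{\tau_0}$, and put $\tau_{j+1}=2\tau_j+d+3$. Apply Proposition 1 with $\tau_{r+1}$, and consider the equation
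$$\xi+\lambda(\xi,P)=\nu,\qquad \xi=(\alpha,\beta).$$
At $c=0$ we have $\lambda=0$ and $\Phi=\mathrm{id}$ for all $\xi$ and $\kappa$. Their derivatives in $c$ are $O(\varepsilon^3)$, while the first $r$ components of $\nu$ have derivative $\kappa\varepsilon^2A$.

Fix a small $\varepsilon>0$. The implicit function theorem gives smooth solutions $c(\alpha,\kappa)$ and $\beta(\alpha,\kappa)$ on a complex neighbourhood of $(\alpha_*,1)$. They commute with conjugation, and have complex linear differentials wherever $\xi\in\mathcal M_{\tau_{r+1}}$. Moreover $\partial_\alpha c(\alpha_*,1)$ is invertible.

Let $\Psi_{\alpha,\kappa}$ be $\Phi$ followed by translation by $c$. At $(\alpha_*,1)$ it is the identity, and its derivative in $\alpha$ is $\big((0,\mathrm{Id},0)+O(\varepsilon^3)\big)\partial_\alpha c$. This gives (ii) at $(\alpha_*,1)$, and hence nearby.

By uniqueness, $c(\kappa\alpha_*,\kappa)=0$ and $\beta(\kappa\alpha_*,\kappa)=\kappa\beta_*$. With $a=\partial_\alpha\beta(\alpha_*,1)$, it follows that
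$$D\beta(\alpha_*,1)(v,b)=av+b(\beta_*-a\alpha_*).$$
By Lemma 3 there is a basis $w_1,\dots,w_{r+1}\in\mathbb Z^r\times\mathbb R$ of $\mathbb R^{r+1}$ such that each $D\beta\,w_j$ is nonintegral at all real points near $(\alpha_*,1)$.

For small $\delta$, let $G_j$ be the Borel set of $(t_1,\dots,t_j)\in(0,\delta)^j$ such that the value of $\xi$ at $(\alpha_*,1)+\sum_{i\le j}t_iw_i$ is Diophantine and lies in $\mathcal M_{\tau_j}$. Apply Lemma 2 in the direction $w_{j+1}$. It shows that the fibre of $G_{j+1}$ over every point of $G_j$ has positive length. By induction and Fubini's theorem, $G_{r+1}$ has positive measure.

By Fubini's theorem again, for some real $\kappa$ the corresponding set of $\alpha$ has positive measure. Take a compact subset $E$ of positive measure with common Diophantine constants. If $\delta$ is small, $\kappa H\circ\Psi_{\alpha,\kappa}$ is close to $H$, so the tori are twisted by (2). They are also close to $T$. ∎

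## 6. The case where the reduced normal forms vanish

**Proposition 7.** *In Proposition 6, suppose that the reduced normal form of $H\circ\Psi_\alpha$ vanishes for every $\alpha\in E$. Then $U$ contains a set of positive measure filled with KAM tori, each homotopic in $U$ to the product of $T$ with $n$ small circles.*

*Proof.* For all $\alpha\in\mathcal O$, let $R_\alpha=H\circ\Psi_\alpha-[H\circ\Psi_\alpha]$ be the part of weight at least 3. Put
$$H_{\alpha,\varepsilon}=\xi_\alpha\cdot\rho+P_{\alpha,\varepsilon},\qquad P_{\alpha,\varepsilon}=\varepsilon^{-2}R_\alpha(\theta,\varepsilon^2y,\varepsilon z)=O(\varepsilon).$$
For $\alpha\in E$ this is the rescaling of $H\circ\Psi_\alpha$. For such $\alpha$, write $N_\alpha$ for the normal form, $Q_\alpha$ for its quadratic part, and $Y_\alpha$ for the series in (4).

Let $\alpha_0\in E$ be a density point and put $x_0=(1,\dots,1)\in\mathbb R^n$. Define $\eta_0$ by $\partial_yQ_{\alpha_0}(\eta_0,x_0)=0$.

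Use polar coordinates $z=\mathsf z(\varphi,I)$ in all normal planes, so that the angles are $\vartheta=(\theta,\varphi)\in\mathbb T^d$. Centre the actions at a point $c=(\eta,x)$ near $(\eta_0,x_0)$. Apply Proposition 1 with $d$ angles, with frequency $\xi_\alpha$, and with $\tau$ so large that $\xi_\alpha\in\mathcal M_\tau$ for all $\alpha\in E$.

We obtain a counterterm $\Lambda(\alpha,c,\varepsilon)=O(\varepsilon)$ and an embedding
$$\mathbf k_{\alpha,c,\varepsilon}(\vartheta)=\Phi(\vartheta,0)+(0,c)=(\vartheta,c)+O(\varepsilon).$$
Both are smooth in all parameters and holomorphic in $(c,\varepsilon)$. For $\alpha\in E$ they satisfy
$$(\xi_\alpha\cdot\partial_\vartheta)\mathbf k=X_{H_{\alpha,\varepsilon}+\Lambda\cdot\rho}\circ\mathbf k, \tag{9}$$
where $X$ denotes the Hamiltonian vector field. If moreover the parameters are real and $\Lambda=0$, then $\mathbf k$ parametrizes a KAM torus.

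*Step 1: formal uniqueness.* Fix $\alpha\in E$. Consider a solution of (9) in formal power series in $\varepsilon$, of the form
$$\mathbf k=(\vartheta+f,\ c_0+h),\qquad f,h,\Lambda=O(\varepsilon).$$
After translating $\vartheta$, we may assume that $f$ has mean zero. The equations are
$$(\xi_\alpha\cdot\partial_\vartheta)f=\Lambda+\partial_\rho P_{\alpha,\varepsilon}\circ\mathbf k,\qquad (\xi_\alpha\cdot\partial_\vartheta)h=-\partial_\vartheta P_{\alpha,\varepsilon}\circ\mathbf k.$$
At each order, the terms involving $P_{\alpha,\varepsilon}$ depend only on lower orders of $\mathbf k$. Since $\xi_\alpha$ is nonresonant, the mean of $c_0+h$ determines $f$, $h$ and $\Lambda$.

The mean action of $\mathbf k_{\alpha,c,\varepsilon}$ is $c+O(\varepsilon)$. Thus every formal solution has counterterm $\Lambda(\alpha,c(\varepsilon),\varepsilon)$, where $c(\varepsilon)=c_0+O(\varepsilon)$ is the unique formal series giving the same mean action. The same holds modulo any power of $\varepsilon$.

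*Step 2: two formal solutions.* Let $Z_\varepsilon=\mathrm{id}+O(\varepsilon)$ be the rescaled formal Birkhoff transformation, so that
$$H_{\alpha,\varepsilon}\circ Z_\varepsilon=\varepsilon^{-2}N_\alpha(\varepsilon^2\rho).$$
First, $Z_\varepsilon(\cdot,c_0)$ solves (9) modulo $\varepsilon^3$ with counterterm $-\varepsilon^2\nabla Q_\alpha(c_0)$. Since $c_0$ is arbitrary, Step 1 gives
$$\Lambda(\alpha,c,\varepsilon)=-\varepsilon^2\nabla Q_\alpha(c)+O(\varepsilon^3),\qquad \alpha\in E. \tag{10}$$
In particular, $Q_\alpha$ is continuous on $E$.

Second, by (4) and the hypothesis, the embedding
$$Z_\varepsilon\big(\cdot,(\varepsilon^{-2}Y_\alpha(\varepsilon^2\tilde x),\tilde x)\big)$$
solves (9) with zero counterterm, for any formal series $\tilde x=x+O(\varepsilon)$. The last $n$ components of the corresponding $c(\varepsilon)$ equal $\tilde x$ plus $\varepsilon$ times a formal function of $(\tilde x,\varepsilon)$. We choose $\tilde x$ order by order so that they equal $x$.

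So for $\alpha\in E$ near $\alpha_0$ and $x$ near $x_0$, there is a formal series $\hat\eta(\varepsilon)$, with $\hat\eta(0)$ near $\eta_0$, such that
$$\Lambda(\alpha,(\hat\eta(\varepsilon),x),\varepsilon)=0. \tag{11}$$

*Step 3: convergence.* For all $\alpha$ near $\alpha_0$, let $\tilde\Lambda$ be obtained from $\Lambda$ by subtracting its term linear in $\varepsilon$ and dividing by $\varepsilon^2$. It is smooth, and holomorphic in $(c,\varepsilon)$. On $E$ we have $\Lambda=\varepsilon^2\tilde\Lambda$ by (10).

By (10) and the twist condition, the first $r$ equations of $\tilde\Lambda=0$ have a unique local solution $\eta(\alpha,x,\varepsilon)$ near $\eta_0$. It is smooth, holomorphic in $(x,\varepsilon)$, and real for real arguments.

For $\alpha\in E$, uniqueness of formal solutions of these $r$ equations identifies its Taylor series in $\varepsilon$ with $\hat\eta$. By (11), the holomorphic function
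$$\varepsilon\mapsto\Lambda(\alpha,(\eta(\alpha,x,\varepsilon),x),\varepsilon)$$
has zero Taylor series. It therefore vanishes on its disc of definition, which is independent of $(\alpha,x)$.

*Step 4: measure.* For real parameters, undo the rescaling and apply $\Psi_\alpha$ to these tori. We obtain a smooth map
$$\Gamma_\varepsilon(\theta,\varphi,\alpha,x)=\Psi_\alpha\big(\theta+O(\varepsilon),\ O(\varepsilon^2),\ \varepsilon\mathsf z(\varphi,x)+O(\varepsilon^2)\big),$$
with error terms estimated in $C^1$. Its derivatives in $(\theta,\alpha)$ are those of $\Psi_\alpha(\theta,0,0)$, up to $O(\varepsilon)$. Its derivative in $(\varphi,x)$ is
$$\varepsilon\big(\partial_z\Psi_\alpha\,D\mathsf z+\partial_\theta\Psi_\alpha\,O(1)+O(\varepsilon)\big).$$
By Proposition 6(ii), $|\det D\Gamma_\varepsilon|$ is at least a positive constant times $\varepsilon^{2n}$ for small $\varepsilon>0$. So $\Gamma_\varepsilon$ is a local diffeomorphism.

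The set of arguments with $\alpha\in E$ has positive measure. Its image has positive measure, lies in $U$, and is a union of KAM tori. ∎

## 7. Proofs of Theorem A and the Corollary

**Proof of Theorem A.** Let $U$ be an open tubular neighbourhood of the given torus. Consider all twisted Diophantine tori in $U$ whose fundamental group maps onto $\pi_1(U)$. Choose one, $T$, of maximal dimension, and apply Proposition 6 to it.

The tori $T_\alpha$, $\alpha\in E$, belong to the same class and have the same dimension. By Proposition 5 and maximality, their reduced normal forms all vanish. Proposition 7 gives the theorem. The fundamental groups of the resulting KAM tori also map onto $\pi_1(U)$. ∎

**Proof of the Corollary.** Statement (H2) is the case $r=0$.

For (H1), let $f$ be a real-analytic symplectic germ at $0\in\mathbb R^{2n}$. In linear symplectic coordinates $Df(0)=R_{2\pi}$, where $R_t$ is the flow of $\beta\cdot I$ and $(1,\beta)$ is Diophantine.

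We first recall why $f$ has an analytic suspension. Form the local mapping torus $(t+2\pi,z)\sim(t,f(z))$. On it, $R_tz$ is well defined modulo $O(|z|^2)$. Cartan's Theorem B holds on real-analytic manifolds [C, Gr]: coherent analytic sheaves have vanishing first cohomology. Hence this 1-jet extends to an analytic map, and we get an analytic family
$$g_t(z)=R_tz+O(|z|^2),\qquad g_{t+2\pi}=g_t\circ f.$$

The push-forwards of the symplectic form by $g_t$ are periodic in $t$ and standard at $0$. Moser's proof of Darboux's theorem gives a periodic analytic correction, tangent to the identity, that makes every $g_t$ symplectic. The isotopy $g_t$ is then generated by a periodic analytic Hamiltonian $h(t,z)=\beta\cdot I+O(|z|^3)$. Its period map is $g_0fg_0^{-1}$.

Put $K=y+h(\theta,z)$ and $H=K+K^2/2$. The circle $\{y=0,z=0\}$ is a Diophantine 1-torus of $H$, and its twist equals 1 by (2). Theorem A gives a set of positive measure of KAM tori near it. On each of them $K$ is constant, so they are also KAM tori of $K$.

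In linearizing coordinates $\vartheta$ on such a torus, the equation $\dot\theta=1$ forces $\theta=k\cdot\vartheta+\mathrm{const}$ for an integer vector $k$. Surjectivity on fundamental groups says that $k$ is primitive. So the section $\{\theta=0\}$ is a single $n$-torus, and its return map is a Diophantine translation.

The coordinate $y$ is determined by $K$ and $z$. Hence the section projects to an embedded invariant Lagrangian torus of the period map. If these projections had a null union, Fubini's theorem would make the union of the suspended tori null as well. ∎

## 8. Proof of Theorem B

We take $d=5$. For $d>5$, add $\sum_{j>5}\omega_j\rho_j$ to the Hamiltonian (15) below; the proof is unchanged.

Put
$$a(s)=(\omega_1,\ \omega_2+s,\ \omega_3+s^2),\qquad Q_k(s)=\omega_4+k\cdot a(s)\quad(k\in\mathbb Z^3).$$
Since $\omega_1\neq0$, the $Q_k$ form a translate of a lattice in the space of real polynomials of degree at most 2. Let $\mathcal K$ be the set of $k$ for which $Q_k\ge1$ on $\mathbb R$.

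### 8.1 Bump functions as rapidly convergent sums of fractions

**Lemma 8.** *Let $g$ be a real function with compact support in $(-2,2)$ and of Gevrey order $14/13$, meaning that $|g^{(j)}|\le C^{j+1}j!^{14/13}$ for all $j$. There are real $b_k,c_k$ such that*
$$g(s)=\sum_{k\in\mathcal K}\frac{b_k+c_ks}{Q_k(s)}\ \text{ on }[-1,1],\qquad \sum_{k\in\mathcal K}(|b_k|+|c_k|)e^{|k|^{3/2}}<\infty .$$

*Proof.* The series for which the last sum is at most 1 form a compact, convex, symmetric subset of $C[-1,1]$. By the Hahn–Banach theorem, it suffices to bound $|\int g\,d\mu|$ uniformly over finite real measures $\mu$ on $[-1,1]$ satisfying
$$\Big|\int\frac{s^i\,d\mu(s)}{Q_k(s)}\Big|\le e^{|k|^{3/2}}\qquad(k\in\mathcal K,\ i=0,1). \tag{12}$$
Let $G(\zeta)=\int(s-\zeta)^{-1}d\mu(s)$. All constants below are independent of $\mu$.

*Step 1: interpolation at complex zeros.* Let $N$ be a positive integer and $\eta=N^{-1/12}$. Suppose $|\zeta|\le4$ and $\operatorname{Im}\zeta\ge5\eta$. We claim that
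$$|G(\zeta)|\le e^{C_1N}+3^{-N}\max_{|w-\zeta|=4\eta}|G(w)|. \tag{13}$$

Choose $N$ points $w_j$ of a square grid of spacing $\eta/(4\sqrt N)$, all within $\eta/2$ of $\zeta$. Put $M=C_0\sqrt N\eta^{-2}=C_0N^{2/3}$, with $C_0$ large. Choose $k_j$ so that the coefficients of $Q_{k_j}$ differ by $O(1)$ from those of $M(s-w_j)(s-\bar w_j)$. Then $|k_j|\le CN^{2/3}$.

On the real line $|s-w_j|^2\ge c\eta^2(1+s^2)$, so $k_j\in\mathcal K$. On the circle $|s-w_j|=\eta/(16\sqrt N)$ we have $|M(s-w_j)(s-\bar w_j)|\ge C_0/16$. By Rouché's theorem, $Q_{k_j}$ has a zero $\zeta_j$ inside this circle. The points $\zeta_j$ lie within $\eta$ of $\zeta$ and are $\eta/(8\sqrt N)$-separated.

The function $1/(s-\zeta_j)$ equals $(s-\bar\zeta_j)/Q_{k_j}(s)$ times the leading coefficient of $Q_{k_j}$. So (12) gives $|G(\zeta_j)|\le e^{CN}$.

By an area count, the $l$-th nearest neighbour of any $\zeta_j$ is at distance at least $c\eta\sqrt{l/N}$. Each Lagrange basis polynomial for these nodes is therefore bounded at $\zeta$ by
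$$\prod_{l=1}^{N-1}C\sqrt{N/l}\le e^{C'N}.$$
Thus the interpolation polynomial of $G$ has modulus at most $e^{C_1N}$ at $\zeta$. Hermite's formula for the remainder is
$$\frac1{2\pi i}\oint_{|w-\zeta|=4\eta}\frac{G(w)}{w-\zeta}\prod_j\frac{\zeta-\zeta_j}{w-\zeta_j}\,dw .$$
Each factor in the product has modulus at most $1/3$. This proves (13).

*Step 2: iteration.* Let $|\zeta|\le3$ and $h=\operatorname{Im}\zeta\in(0,1]$. Put
$$\varrho=1+\frac1{2C_1},\qquad N_0=\lceil Ch^{-12}\rceil,\qquad N_j=\lceil N_0\varrho^j\rceil,$$
with $C$ so large that $5\sum_jN_j^{-1/12}\le h/2$.

Apply (13) successively with $N_0,N_1,\dots$. All points that occur satisfy $|w|\le4$ and $\operatorname{Im}w\ge h/2$. The function $G$ is bounded there, so the remainder tends to zero. Since $N_0+\dots+N_{j-1}\ge2C_1N_0(\varrho^j-1)$, we get
$$|G(\zeta)|\le\sum_{j\ge0}e^{C_1N_j-(N_0+\dots+N_{j-1})}\le Ce^{2C_1N_0}\le\exp(C'h^{-12}).$$
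The same bound holds in the lower half-plane, by symmetry.

*Step 3: conclusion.* By Dyn'kin's extension theorem [D], $g$ has a $C^1$ extension $\tilde g$ to $\mathbb C$, supported in $[-2,2]+i[-1,1]$, with
$$|\bar\partial\tilde g(\zeta)|\le C\exp(-c|\operatorname{Im}\zeta|^{-13}).$$
The Cauchy–Pompeiu formula gives
$$\Big|\int g\,d\mu\Big|\le\frac1\pi\iint|\bar\partial\tilde g|\,|G|.$$
By Step 2 this is bounded independently of $\mu$. ∎

### 8.2 The Hamiltonian

Consider the following condition on $s$:
$$|k\cdot a(s)|\ge\tfrac12s^4e^{-|k|}\quad\text{for all }k\in\mathbb Z^3\setminus\{0\}. \tag{14}$$
It fails on a neighbourhood of every $s\ne0$ with $(\omega_2+s)/\omega_1\in\mathbb Q$. Choose such points in $(-1,1)$ accumulating only at $0$, from both sides. Remove from $[-1,1]\setminus\{0\}$ small open intervals about them, with disjoint closures, on which (14) fails. What remains is a union of compact intervals $\Delta_1,\Delta_2,\dots$. Each is at positive distance from $0$ and from the union of the others.

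Gevrey classes of order greater than 1 contain cutoff functions. So there is $g_n$ as in Lemma 8 that equals $s^{-4}$ on $\Delta_n$ and vanishes on all the other intervals. Choose real numbers $\gamma_n$, as small as we please, with
$$(\omega_5+\gamma_n)/\omega_4\in\mathbb Q .$$
Summing the expansions of the functions $\gamma_ng_n$, we obtain real $b_k,c_k$ such that
$$s^4\sum_{k\in\mathcal K}\frac{b_k+c_ks}{Q_k(s)}=\gamma_n\quad\text{on }\Delta_n,\text{ for every }n,$$
with $\sum(|b_k|+|c_k|)e^{|k|^{3/2}}$ as small as we please.

For complex $|J|,|s|<1$ define
$$F_k(J,s)=\big(2|b_k|+2|c_k|-J(b_k+c_ks)\big)^{1/2},\qquad F(\theta,J,s)=\sum_{k\in\mathcal K}F_ke^{ik\cdot\theta}.$$
Each $F_k$ is holomorphic, and real for real arguments. We take the $\gamma_n$ so small that
$$\sum_k(1+|k|)e^{|k|}\sup|F_k|\le\tfrac14.$$

Write $\vartheta=(\theta,\chi,\varphi)\in\mathbb T^3\times\mathbb T\times\mathbb T$ and $\rho=(y,\rho_4,J)$. Put
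$$w=\sqrt{1+\rho_4}\,e^{-i\chi},\qquad V(\theta)=\sum_{k\in\mathbb Z^3}e^{-|k|}\cos(k\cdot\theta),$$
$$K_s=a(s)\cdot y+\omega_4\rho_4+\omega_5J+2s^2\operatorname{Re}(\bar wF)+s^4V(\theta). \tag{15}$$
We have $\operatorname{Re}(\bar wF)=\sqrt{1+\rho_4}\sum_kF_k\cos(k\cdot\theta+\chi)$. So $K_s$ is real-analytic in $(\vartheta,\rho,s)$ and even in $\vartheta$.

At $\rho=0$, $s=0$, both $K_s$ and $\partial_sK_s$ vanish. The equation $K_s(\vartheta,\rho)=s$ therefore defines a real-analytic function $s=H(\vartheta,\rho)$ on a neighbourhood $U$ of $\mathbb T^5\times\{0\}$. It is even in $\vartheta$, and $H=\omega\cdot\rho+O(|\rho|^2)$.

On the level $H=s$ we have $(1-\partial_sK_s)\,dH=dK_s$. So the flow of $H$ on that level is a time change of the flow of $K_s$. We shrink $U$ so that $dH\neq0$ and $|\partial_sK_s|,|H|,|\rho|<1/2$ on $U$, using $\ell^1$ norms.

### 8.3 Almost no energy level contains a torus with a dense orbit

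For almost every $s$, the vector $a(s)$ is Diophantine. Indeed, the polynomials $k\cdot a(s)$, $k\ne0$, have degree at most 2 and coefficient norms bounded below, so the sublevel estimate and the Borel–Cantelli lemma apply. Also, for all but countably many $s$, no $Q_k(s)$ with $k\in\mathbb Z^3$ vanishes.

Fix $s\neq0$ with both properties. Suppose that $\mathcal T\subset U\cap\{H=s\}$ is an invariant Lagrangian $C^1$ torus with a dense orbit. We derive a contradiction.

The equations of $K_s$ include
$$\dot\theta=a(s),\qquad \dot J=0,\qquad \dot w=-i(\omega_4w+s^2F),\qquad \dot\varphi=\omega_5+2s^2\operatorname{Re}(\bar w\,\partial_JF).$$
Thus $J$ is constant on $\mathcal T$, and we fix its value. Put
$$W(\theta)=-s^2\sum_{k\in\mathcal K}\frac{F_k}{Q_k(s)}e^{ik\cdot\theta},\qquad u=w-W(\theta).$$
Then $\dot u=-i\omega_4u$. Moreover $u\ne0$, because $|W|\le1/4<|w|$.

*Step 1: $s$ satisfies (14).* We have
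$$-\dot y=s^4\partial_\theta V+2s^2\operatorname{Re}(\bar W\partial_\theta F)+2s^2\operatorname{Re}(\bar u\,\partial_\theta F).$$
Multiply by $e^{-ik\cdot\theta}$, with $k\neq0$, and average over time along an orbit in $\mathcal T$.

* The first term contributes a vector of norm $s^4|k|e^{-|k|}$.
* The second contributes at most $s^4e^{-|k|}/8$, by the bound on the $F_k$.
* The third contributes zero, because its frequencies have the form $\pm Q_{k'}(s)\neq0$.

Integration by parts bounds the average of the left side by $|k\cdot a(s)|\sup|y|\le|k\cdot a(s)|$. This proves (14). Hence $s\in\Delta_n$ for some $n$.

*Step 2: an extra first integral.* The mean over $\theta$ of $2s^2\operatorname{Re}(\bar W\partial_JF)$ is
$$-s^4\sum_k\frac{\partial_J(F_k^2)}{Q_k(s)}=s^4\sum_k\frac{b_k+c_ks}{Q_k(s)}=\gamma_n .$$
Since $a(s)$ is Diophantine, this function minus its mean is the time derivative of an analytic function of $\theta$. Also,
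$$2s^2\operatorname{Re}(\bar u\,\partial_JF)=\frac d{dt}\,2s^2\operatorname{Re}\sum_{k\in\mathcal K}\frac{\bar u\,\partial_JF_k\,e^{ik\cdot\theta}}{iQ_k(s)} .$$
So there is a smooth real function $h(\theta,u)$ with
$$\frac d{dt}\big(\varphi-h(\theta,u)\big)=\omega_5+\gamma_n=\frac pq\,\omega_4$$
for some integers $p$ and $q\ge1$.

The nowhere vanishing function
$$\mathcal G=u^p\,e^{iq(\varphi-h(\theta,u))}$$
is therefore constant along orbits. Since one orbit is dense, $\mathcal G$ is constant on $\mathcal T$.

On the other hand, $\mathcal T$ is Lagrangian and $J$ is constant on it. So the Hamiltonian vector field $\partial_\varphi$ of $J$ is tangent to $\mathcal T$. But $\partial_\varphi\mathcal G=iq\mathcal G\ne0$, a contradiction.

Every torus with a dense orbit lies in a single level of $H$. We have shown that the levels containing an invariant Lagrangian one correspond to a null set of values. Since $dH\neq0$ on $U$, the union of those levels has measure zero. ∎
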